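\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\SL{{\rm SL}}
\def\Ind{{\rm Ind}}
\def\End{{\rm End}}
\def\Tr{{\rm Tr}}
\def\diag{{\rm diag}}
\def\cD{{\mathcal D}}
\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}
\def\cK{{\mathcal K}}
\def\cN{{\mathcal N}}
\def\cV{{\mathcal V}}
\def\bG{{\mathbf G}}

\begin{document}

\title[Modular symbols in cyclotomic towers]{Residual
equidistribution of modular symbols in cyclotomic towers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper concerns the distribution of modular symbols with prime
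power denominator. The theory of limiting modular symbols in
\cite{MM}, \cite{Mar} rests on the equidistribution of the coset
attached to the continued fraction of a random real number. Special
values of $L$--functions involve instead the fractions $a/q$ with a
single denominator $q$. Mazur and Rubin conjectured that the modular
symbols of an elliptic curve at these fractions equidistribute modulo
a prime, and He and Yan conjectured that the fractions $a/p^n$
equidistribute among the cusps of abelian noncongruence covers. We
prove both statements for $q=p^n$, for every prime $p$, outside a
sparse set of exponents: the discrepancy exceeds $\epsilon$ for only
$O(\epsilon^{-A})$ exponents $n$ in any interval $[X,2X]$, however
large $X$ is (Theorem \ref{cusps}). The result holds for every finite
index subgroup of the modular group, and for denominators composed of
any fixed finite set of primes. It follows from a repulsion principle
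for noncongruence Kloosterman sums (Theorem \ref{main}), which we
derive from a spectral gap for the action of the modular group on
certain matrix algebras. We then apply it to the homology of modular
curves, to elliptic curves, and to the Mazur--Swinnerton-Dyer measure.
We do not prove that the exceptional exponents are finite in number.

\section{Modular symbols and cusps}

Let $\Gamma=\SL(2,\Z)$ and
$u=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Let
$G\subset\Gamma$ be a finite index subgroup containing $-1$, with
compact modular curve $\overline X_G$. If $x,y\in\P^1(\Q)$ are
$G$--equivalent, the geodesic joining them defines the modular symbol
$\{x,y\}_G\in H_1(\overline X_G,\Z)$. For fixed $x$, its reduction
modulo an integer records the cusp represented by $y$ on a finite
abelian cover of $\overline X_G$. In general this cover is not defined
by congruence conditions.

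The residual conjecture of Mazur and Rubin is recorded in
\cite[Conjecture B]{LS}, cf.~\cite[\S 1.3]{HY}. It was proved on
average over the denominators $q\le Q$ in \cite{LS} and \cite{CN}.
For a single denominator, \cite{CN} treats some Eisenstein cases, where
the symbol reduces to a Dirichlet character, and \cite{KL} proves the
Gaussian law for the real values of the symbols. For $q=p^n$ with $n$
large, He and Yan showed that every admissible residue class is attained
\cite[Theorem 1.4]{HY}. The corresponding equidistribution statement
is the case $r=1$ of their Conjecture 1.1.

Throughout, $S$ is a fixed nonempty finite set of primes, and an
{\em $S$--number} is a positive integer with all prime factors in
$S$.

\subsection{Discrepancy}

Write $w(c)$ for the width of a cusp $c$ of $G$. Let $\nu_q$ be the law
of the cusp represented by $a/q$, where $a$ is uniform among the
residues modulo $w(\infty)q$ which are prime to $q$. Let $\overline G$
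be the smallest congruence subgroup containing $G$, and let $\pi$ be
the projection from cusps of $G$ to cusps of $\overline G$. The measure
$\pi_*\nu_q$ is determined by congruences. Spreading it over the
fibers in proportion to the widths, we set
\begin{equation}\label{disc}
\cD_G(q)=\sum_c\left|\nu_q(c)-
\frac{w(c)}{w(\pi c)\,[\overline G:G]}\,(\pi_*\nu_q)(\pi c)\right| .
\end{equation}

\subsection{Kloosterman sums}

\begin{defn}
A finite dimensional unitary representation $\rho$ of $\Gamma$ on $V$,
with finite image and $\rho(-1)=1$, is purely noncongruence if no
nonzero vector is fixed by a congruence subgroup. If $\Pi$ is the
orthogonal projection on the $u$--fixed vectors, we set
$$ K_\rho(q)=\frac1q\sum_{\substack{a\bmod q\\(a,q)=1}}
\Pi\,\rho(\gamma_{a/q})\,\Pi, $$
where $\gamma_{a/q}\in\Gamma$ has first column $(a,q)$.
\end{defn}

The entries of $qK_\rho(q)$ are the Kloosterman sums in the constant
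terms of the Eisenstein series of $\rho$. The trivial bound is
$\|K_\rho(q)\|\le1$.

\begin{lem}\label{reduce}
For each $G$ there is a purely noncongruence $\rho$ with
$\cD_G(q)\ll_G (q/\varphi(q))\,\|K_\rho(q)\|$.
\end{lem}

\proof
Let $\Gamma$ act on $\ell^2(G\backslash\Gamma)$ by right translation.
The vectors fixed by some congruence subgroup are the pullbacks from
$\overline G\backslash\Gamma$. Let $\rho$ be their orthogonal
complement. A cusp $c$ is a $u$--orbit of size $w(c)$ in
$G\backslash\Gamma$. Let $f$ be the projection to $\rho$ of its
indicator function. The difference in \eqref{disc} is then the mean over $a$
of
$f(G\gamma_{a/q})=\langle\rho(\gamma_{a/q})f,1_{\{G\}}\rangle$.
Averaging over $a\mapsto a+jq$ replaces $1_{\{G\}}$ by a $u$--fixed
vector, and the estimate follows.
\endproof

The map $\gamma\mapsto-\gamma^{-1}$ preserves the lower left entry, so
$K_\rho(q)$ is self--adjoint. By polarization, it is enough to estimate
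the real numbers
$$ K(q)=\langle e,K_\rho(q)e\rangle $$
for finitely many $u$--fixed unit vectors $e$. We fix a purely
noncongruence $\rho$ and such a vector $e$. Implied constants may
depend on $\rho$ and $S$.

\section{Hecke representations}

Let $M_m$ be the set of integer $2\times2$ matrices with coprime
entries and determinant $m$. Taking the row space modulo $m$
identifies $\P_m=\Gamma\backslash M_m$ with $\P^1(\Z/m)$. The class of
$\left(\begin{smallmatrix}1&j\\0&m\end{smallmatrix}\right)$ corresponds
to $(1:j)$. Consider
$$ \cH_m=\{F:M_m\to V \ :\ F(\gamma g)=\rho(\gamma)F(g)\},\qquad
\|F\|^2=\frac1m\sum_{g\in\P_m}\|F(g)\|^2, $$
with the unitary action $(\gamma F)(g)=F(g\gamma)$. It is the
orthogonal sum of fibers $V_v\cong V$, for $v\in\P_m$. We write
$T(v,v'):V_{v'}\to V_v$ for the blocks of an operator $T$.

Let $z$ be the column vector $(1,0)$. For a primitive vector
$x=\gamma z\in\Z^2$ put $e(x)=\rho(\gamma)e$, and put $e(x)=0$ if $x$
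is not primitive. For primitive $x$, define $\Phi_x\in\cH_m$ by
$\Phi_x(g)=e(gx)$.

\begin{lem}\label{hecke}
We have $\gamma\Phi_x=\Phi_{\gamma x}$ and $\|\Phi_x\|=1$. For all
$h\ge1$,
$$ K(mh)=\frac1h\sum_{\substack{a\bmod h\\(a,h)=1}}
\langle\Phi_z,\Phi_{(a,h)}\rangle . $$
\end{lem}

\proof
The first identity is immediate. The vector $gz$ is primitive exactly
on the $m$ classes $(1:j)$, which gives the norm. Evaluating on their
representatives, we find
$\langle\Phi_z,\Phi_{(a,h)}\rangle=
m^{-1}\sum_{j\bmod m}\langle e,e((a+jh,mh))\rangle$.
Now sum over $a$.
\endproof

\subsection{The congruence kernel}

For a prime $p$ let $\alpha_k=\diag(p^k,p^{-k})$, and let $\rho_{p,k}$
be the representation
$$ \rho_{p,k}(\gamma)T=
\rho(\gamma)\,T\,\rho(\alpha_k\gamma\alpha_k^{-1})^{-1} $$
of $\Gamma\cap\alpha_k^{-1}\Gamma\alpha_k$ on $\End(V)$. The following
is a variant of Ihara's lemma. For abelian covers it is close to
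\cite[Proposition 2.5]{HY}, see also \cite[\S 4]{CDT}.

\begin{lem}\label{ihara}
There is $k_0$ such that, for $p\in S$ and $k>k_0$, no nonzero vector
of $\rho_{p,k}$ is fixed by a congruence subgroup.
\end{lem}

\proof
Let $C$ be the kernel of $\widehat\Gamma\to\SL(2,\widehat\Z)$, and let
$\Delta=\SL(2,\Z[1/p])$. We use two known facts. Every finite index
subgroup of $\Delta$ is a congruence subgroup \cite{Men}. For every
prime $\ell$, the space
${\rm Hom}(C,\F_\ell)=\varinjlim H^1(\Gamma(n),\F_\ell)$ has no nonzero
$\SL(2,\widehat\Z)$--invariant element \cite[Theorem 4.5.2]{CDT}.

Completing $\Delta$ with respect to the finite index subgroups of
$\Gamma$ gives an exact sequence of locally compact groups
$$ 1\to C\to\widehat\Delta\to\SL(2,\Q_p)\times U\to1,\qquad
U=\prod_{p'\ne p}\SL(2,\Z_{p'}). $$
We claim that an open subgroup $C'\subset C$ which is normal in
$\widehat\Delta$ equals $C$. Put $\cG=\widehat\Delta/C'$ and $Z=C/C'$,
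and let $\cG_p\subset\cG$ be the preimage of $\SL(2,\Q_p)$. By the first
fact and the density of $\Delta$, every continuous homomorphism from
$\cG$ to a profinite group kills $\cG_p$. Applied to
$\cG\to{\rm Aut}(Z)$, this shows that $Z$ is central in $\cG_p$. Since
$\SL(2,\Q_p)$ is perfect, the quotient of $\cG$ by the closure of
$[\cG_p,\cG_p]$ is profinite, so that closure is $\cG_p$. An element
of $\cG$ lying over $U$ conjugates each $x\in\cG_p$ into $xZ$. It
therefore fixes all commutators, and centralizes $\cG_p$. Thus $Z$ is
central in $\cG$, and the second fact gives $Z=1$.

Suppose now that the lemma fails for some $p$ and infinitely many $k$.
For each such $k$, the restriction $\rho|_C$ shares an irreducible
constituent with its conjugate by $\alpha_k$. There are finitely many
constituents, so the class of one of them, say $\theta$, is fixed by
some $\alpha_k$ with $k\ne0$. The stabilizer of this class in
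$\widehat\Delta$ contains $C$ and the open subgroup
$\ker(\rho|_{\widehat\Gamma})$. Its image meets $\SL(2,\Q_p)$ in an
open subgroup normalized by $\alpha_k$. Such a subgroup contains the
upper and lower unipotent groups, hence is all of $\SL(2,\Q_p)$. So
$\theta$ has finitely many conjugates. By the claim, the intersection
of their kernels is $C$. Then $\theta$ is trivial, which is impossible
since $\rho$ is purely noncongruence.
\endproof

\subsection{Spectral theory}

Let $\bG=\SL(2,\R)$ and $a_r=\diag(r^{-1/2},r^{1/2})$. A unitary
representation has a {\em gap} if it has no almost invariant vectors.
A family has a {\em uniform gap} if its direct sum has a gap. We use
three standard results.

\begin{enumerate}
\item[(a)] A representation $\theta$ of $\Gamma$ has a gap if and only
if $\Ind_\Gamma^\bG\theta$ has one (\cite[Ch.~III, \S 1]{Mg},
\cite{BC}).
\item[(b)] If $\Gamma'\subset\Gamma$ has finite index, the Cayley
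graphs of the groups $\Gamma'/(\Gamma'\cap\Gamma(n))$, with respect to a
fixed finite generating set of $\Gamma'$, are expanders \cite{BV}.
\item[(c)] If a representation of $\bG$ has a gap, there is $\delta>0$
with $|\langle a_r\Psi,\Psi'\rangle|\ll r^{-\delta}\|\Psi\|\|\Psi'\|$
for all $r\ge1$ and all ${\rm SO}(2)$--fixed vectors $\Psi,\Psi'$
\cite[Ch.~V]{HT}.
\end{enumerate}

\begin{lem}\label{fixedgap}
Fix $p\in S$ and $k>k_0$. As $\Gamma_1$ runs over the congruence
subgroups of $\Gamma\cap\alpha_k^{-1}\Gamma\alpha_k$, the
representations $\Ind_{\Gamma_1}^\bG\rho_{p,k}$ have a uniform gap.
\end{lem}

\proof
Choose $\Gamma'\subset\ker\rho_{p,k}$ normal of finite index in
$\Gamma$. The representation $\Ind_{\Gamma_1}^\Gamma\rho_{p,k}$ is
trivial on some $\Gamma'\cap\Gamma(n)$, and has no invariant vector by
Lemma \ref{ihara}. On the $\Gamma'$--fixed vectors it factors through
the fixed finite group $\Gamma/\Gamma'$. On their orthogonal complement
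we apply (b). The result follows from (a).
\endproof

For $v,v'\in\P_m$, let $d(v,v')$ be the least divisor $d$ of $m$ such
that $v\equiv v'$ modulo $m/d$. The group $\Gamma$ acts by conjugation
on $\End(\cH_m)$, which we endow with the Hilbert--Schmidt norm
$\|\cdot\|_2$.

\begin{prop}\label{gap}
There is $d_0$ such that the representations
$$ \cK_m=\{T\in\End(\cH_m):T(v,v')=0\text{ whenever }d(v,v')\le d_0\}
$$
have a uniform gap, as $m$ runs over the $S$--numbers.
\end{prop}

\proof
Choose $k_1$ with $2^{k_1-k_0}\ge2\dim V$, and put
$d_0=\prod_{p\in S}p^{k_1+3}$. It suffices to consider $T$ supported on
one $\Gamma$--orbit $O$ of pairs. There is then $p\in S$ such that
$p^{k_1+3}$ divides $d(v,v')$ on $O$. We take $L^2$ norms with respect
to uniform probability measures. Suppose that $\|T\|=1$ and that a
fixed finite generating set moves $T$ by at most $\epsilon$. We must
show that $\epsilon\gg1$.

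The function $\|T(v,v')\|_2$ on $O$ is also moved by at most
$\epsilon$. By (b), it is within $O(\epsilon)$ of the constant $1$.
After changing $T$ by $O(\epsilon)$, we may assume that
$\|T(v,v')\|_2=1$ at every point of $O$.

Let $B(v)$ be the set of the $p^{k_1}$ points congruent to $v$ modulo
$m/p^{k_1}$. If $(v,v')\in O$, then $B(v)\times\{v'\}\subset O$. To see
this, we may work modulo the $p$--part of $m$ and choose coordinates with
$v'=(1:0)$ and $v=(1:j)$. Every point of $B(v)$ has the form
$(1:j(1+p^3j'))$. Since $1+p^3j'$ is a square, a diagonal matrix of
determinant one carries $v$ to this point and fixes $v'$.

On the set of triples with $(v_1,v')\in O$ and $v_2\in B(v_1)$, define
$$ T'(v_1,v_2,v')=T(v_1,v')\,T(v_2,v')^*:V_{v_2}\to V_{v_1}. $$
Both projections to $O$ preserve the measure, so the generators move
$T'$ by $O(\epsilon)$. For each $B=B(v)$,
$$ \frac1{|B|^2}\sum_{v_1,v_2\in B}\|T'(v_1,v_2,v')\|_2^2=
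\Big\|\frac1{|B|}\sum_{v_1\in B}T(v_1,v')^*T(v_1,v')\Big\|_2^2
\ge\frac1{\dim V}, $$
because the operator on the right has trace one. The triples with
$d(v_1,v_2)\le p^{k_0}$ contribute at most $p^{k_0-k_1}$. Hence the
restriction of $T'$ to the triples with $d(v_1,v_2)=p^k$,
$k_0<k\le k_1$, has squared norm at least $1/(2\dim V)$.

It remains to see that the sections over orbits of these triples have
a uniform gap. The stabilizer $\Gamma_2$ of such a triple contains
$\Gamma(m)$. Moving $v_1$ to $(1:0)$ takes $v_2$ to $(1:j)$, with $j/m$
of denominator $p^k$, and
$\left(\begin{smallmatrix}1&j/m\\0&1\end{smallmatrix}\right)$ lies in
$\Gamma\alpha_k\Gamma$. So $v_1,v_2$ have representatives with
$g_2=\alpha_kg_1$. An element $\gamma\in\Gamma_2$ acts on the fiber by
$\rho_{p,k}(g_1\gamma g_1^{-1})$. Since $g_1/\sqrt m\in\bG$, the space of
sections over the orbit induces to the representation
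$\Ind_{g_1\Gamma_2g_1^{-1}}^\bG\rho_{p,k}$ of $\bG$. Only finitely many pairs
$(p,k)$ occur, so Lemma \ref{fixedgap} and (a) apply.
\endproof

\section{Shifts}

We now express $K(mh)$ as a correlation along a cross section of the
horocycle flow, similar to the section in \cite{AC}. For $g\in\bG$ and
primitive $x\in\Z^2$, write $gx=b(x)\cdot(s(x),1)$ when the second
coordinate is nonzero. We call $s(x)$ the slope, and put
$$ \cV(g)=\{x\text{ primitive}:1\le b(x)<2\}. $$
Left multiplication of $g$ by
$n_t=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$
preserves $\cV(g)$ and adds $t$ to all slopes. Let $\Omega$ be the set
of matrices
$$ \omega=\begin{pmatrix}0&-1/b\\ b&b\xi\end{pmatrix},\qquad
1\le b<2,\quad0\le\xi<1, $$
with the measure $d\omega=b\,db\,d\xi$. At $\omega$ we have $b(z)=b$
and $s(z)=0$. Haar measure in the coordinates $n_t\omega$ is
$dt\,d\omega$. Hence, if $f\ge0$ and
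$f(g\gamma,\gamma^{-1}x)=f(g,x)$, unfolding gives
\begin{equation}\label{unfold}
\int_{\bG/\Gamma}\sum_{x\in\cV(g)}f(g,x)\,dg=
\int_\Omega\int_\R f(n_t\omega,z)\,dt\,d\omega .
\end{equation}

For $x\in\cV(g)$ and an integer $h\ne0$, the integer solutions of
$\det(x,y)=h$ form a coset of $\Z x$. At most one of them lies in
$\cV(g)$, and we call it $\sigma_hx$. The partially defined map
$\sigma_h$ is injective, with inverse $\sigma_{-h}$, and
\begin{equation}\label{slope}
s(\sigma_hx)=s(x)-\frac h{b(x)\,b(\sigma_hx)} .
\end{equation}
By a {\em shift} we mean a composition of such maps. A term with an
undefined argument is read as zero. If $\tau$ is a shift, and if $f$ as
above is bounded and invariant under the $n_t$, then
\begin{equation}\label{transport}
\int_\Omega f(\omega,\tau z)\,d\omega\le\int_\Omega f(\omega,z)\,d\omega .
\end{equation}
Indeed, $\tau$ maps the points with $|s|\le Y$ injectively to points
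with $|s|\le Y+O_\tau(1)$. Apply \eqref{unfold}, divide by $2Y$, and let
$Y\to\infty$.

\begin{lem}\label{corr}
For $h\ge1$ we have
$K(mh)=\int_\Omega\langle\Phi_z,\Phi_{\sigma_hz}\rangle\,d\omega$.
\end{lem}

\proof
We have $\sigma_hz=(a,h)$ exactly when $a$ is prime to $h$ and
$1\le b(a+h\xi)<2$. For fixed $b$, each reduced class of $a$ modulo $h$
occurs on a set of $\xi$ of measure $1/(bh)$. The formula follows from
Lemma \ref{hecke}.
\endproof

\subsection{Transversality}

\begin{lem}\label{trans}
Let $N\ge10$ be an integer. Consider either of the following families
of at most $N$ shifts.
\begin{enumerate}
\item $\tau_i=\sigma_{h_i}$, where $h/2\le h_i\le h$, and no ratio
$h_i/h_j$ with $i\ne j$ is a quotient of two integers in $[1,N]$.
\item $\tau_i=\sigma_h\sigma_{-h_i}$, where the successive ratios in
the sequence of positive integers $h_1,\dots,h_k,h$ are at least $N^6$.
\end{enumerate}
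Then $|s(\tau_iz)|\le h$. For $i\ne j$, the set of $\omega$ where
\begin{equation}\label{collide}
|s(\tau_iz)-s(\tau_jz)|\le2h/N
\end{equation}
has measure $O(1/N)$, with an absolute constant.
\end{lem}

\proof
The first assertion follows from \eqref{slope}. For the second, fix
$b$ and rename the two indices $1,2$, with $h_1<h_2$. Suppose that
functions $f_1,f_2$ on an interval $I$ satisfy
\begin{equation}\label{weyl}
\int_I\exp(2\pi i(k_1f_1+k_2f_2))\,d\xi\ll N^{-2}|I|,
\qquad0<\max|k_i|\le N .
\end{equation}
Majorizing by a product of Fej\'er kernels, we see that $(f_1,f_2)$
modulo $\Z^2$ lies in a given square of side $1/N$ on a set of measure
$O(N^{-2}|I|)$. It therefore lies within $O(1/N)$ of a given segment of
bounded length on a set of measure $O(|I|/N)$.

In case (1), write $\tau_iz=(a_i,h_i)$ and
$\theta_i=a_i+h_i\xi\in(1/2,2)$. The slope is $-h_i/(b^2\theta_i)$, so
\eqref{collide} implies $\theta_2=(h_2/h_1)\theta_1+O(1/N)$. Take
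$I=[0,1]$ and $f_i=h_i\xi$. The integrals \eqref{weyl} vanish, and this
case follows.

In case (2), write $x_i=\sigma_{-h_i}z=(a_i,-h_i)$ and
$\theta_i=a_i-h_i\xi$, so that $b(x_i)=b\theta_i$. Divide $[0,1]$ into
intervals $I$ of length $1/(Nh_2)$. Only $O(1)$ pairs $(a_1,a_2)$ occur
on each $I$, and we fix one. Throughout $I$, each $\theta_i$ lies in
$[1/4,3]$ and varies by at most $1/N$. Since $\det(x_i,z)=h_i$, we have
$\tau_iz=(h/h_i)z+\lambda_ix_i$, where $\lambda_i$ modulo $1$ is
determined by $a_i$. Put
$$ f_i=\frac h{h_i\theta_i},\qquad
\eta_i=\frac{b(\tau_iz)}{b(x_i)}=f_i+\lambda_i\in(1/2,2). $$
By \eqref{slope}, $s(\tau_iz)=-h/(b^2\theta_i^2\eta_i)+O(h_i)$. Thus
\eqref{collide} implies $\eta_2=\kappa\eta_1+O(1/N)$, where $\kappa$ is
the value of $\theta_1^2/\theta_2^2$ at one point of $I$.

We check \eqref{weyl} by van der Corput's lemma, using
$f_i'=h/\theta_i^2$ and $f_i''=2hh_i/\theta_i^3$. If $k_2\ne0$, then
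$|k_1f_1''+k_2f_2''|\gg hh_2$, and the integral is $O((hh_2)^{-1/2})$.
If $k_2=0$, the first derivative is monotone and $\gg h$ in absolute
value, so the integral is $O(1/h)$. Both bounds are $O(N^{-2}|I|)$,
because $h\ge N^6h_2$. Summing over $I$ completes the proof.
\endproof

\section{Density operators}

In this section we show that, on average, $\Phi_z$ cannot correlate
with many vectors whose slopes are well spread. The vectors with slope
in a short interval are captured by a projection which is small on most
vectors of a longer interval. The use of the Powers--St{\o}rmer
inequality for this purpose comes from the theory of amenable
representations \cite{Bek}. A related use of density operators appears
in \cite{KW}.

Let $m$ be an $S$--number. For $r\ge1$ and $g\in\bG$, define
$$ R_r(g)=\frac1r\sum_{\|gx\|^2\le8r}\Phi_x\Phi_x^*,\qquad
\Psi_r(g)=R_r(g)^{1/2}, $$
where $x$ is primitive and $\Phi_x\Phi_x^*$ is the projection on the line
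through $\Phi_x$.

\begin{lem}\label{affinity}
There is $\delta\in(0,1/2]$, independent of $m$, such that for
$1\le r\le r'$,
$$ \int_{\bG/\Gamma}\Tr\big(\Psi_r(a_rg)\,\Psi_{r'}(a_{r'}g)\big)\,dg
\ll(r/r')^\delta+(r'/m)^{1/2}. $$
\end{lem}

\proof
A planar lattice of covolume one has $O(r)$ primitive vectors of
squared length at most $8r$, uniformly in the lattice. Hence $R_r(g)$
has trace $O(1)$ and rank $O(r)$, and its diagonal blocks have trace
$O(1/m)$. Writing $t_v=\Tr\,\Psi_r(g)(v,v)$, we obtain
$$ \|\Psi_r(g)\|_2\ll1,\qquad\sum_vt_v\ll r^{1/2},\qquad
t_v\ll m^{-1/2}. $$
Decompose $\Psi_r=\Psi_r^\sharp+\Psi_r^\flat$ according to
$\End(\cH_m)=\cK_m\oplus\cK_m^\perp$. Positivity gives
$\|\Psi_r(g)(v,v')\|_2^2\le t_vt_{v'}$. Each $v$ has $O(1)$ points $v'$
with $d(v,v')\le d_0$, so
$$ \|\Psi_r^\flat(g)\|_2^2\ll\sum_vt_v^2\ll(r/m)^{1/2}. $$
This accounts for the second term. We also have
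$\Psi_r^\sharp(kg\gamma)=\gamma^{-1}\Psi_r^\sharp(g)\gamma$ for
$k\in{\rm SO}(2)$ and $\gamma\in\Gamma$. Thus $\Psi_r^\sharp$ is an
${\rm SO}(2)$--fixed vector of bounded norm in
$\Ind_\Gamma^\bG\cK_m$. The remaining part of the integral is a matrix
coefficient at $a_{r'/r}$, which we bound by Proposition \ref{gap}, (a)
and (c).
\endproof

\begin{prop}\label{key}
Let $\tau_i$ be a family as in Lemma \ref{trans}, with
$N\le h\le\sqrt m$. Then
$$ \sum_i\int_\Omega|\langle\Phi_z,\Phi_{\tau_iz}\rangle|\,d\omega
\ll N^{1-\delta/2}. $$
\end{prop}

\proof
Put $r=h/N$, $R=R_r(a_rg)$ and $R'=R_{2h}(a_{2h}g)$. Let $P(g)$ be the
spectral projection of $R-R'$ on its positive eigenvalues, so that
$P(g\gamma)=\gamma^{-1}P(g)\gamma$. The Powers--St{\o}rmer inequality
\cite{PS} states that $\|R^{1/2}-R'^{1/2}\|_2^2\le\Tr|R-R'|$. It gives
$$ \Tr(R(1-P))+\Tr(R'P)=\tfrac12\Tr\big(R+R'-|R-R'|\big)
\le\Tr(R^{1/2}R'^{1/2}). $$
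By Lemma \ref{affinity}, the right hand side has integral
$O(N^{-\delta})$, since $h/m\le1/h\le1/N$. Every $x\in\cV(g)$ with
$|s(x)|\le r$ occurs in $R$, and every $x\in\cV(g)$ with $|s(x)|\le2h$
occurs in $R'$. Writing $P_t=P(n_t\omega)$, we get from \eqref{unfold}
\begin{align}
\int_\Omega\int_{|t|\le r}\|(1-P_t)\Phi_z\|^2\,dt\,d\omega
&\ll rN^{-\delta},\label{short}\\
\int_\Omega\int_{|t|\le2h}\|P_t\Phi_z\|^2\,dt\,d\omega
&\ll hN^{-\delta}.\label{long}
\end{align}

For $y=\tau_iz$ and any $t$, we have
$$ |\langle\Phi_z,\Phi_y\rangle|\le\|P_t\Phi_z\|+\|(1-P_t)\Phi_y\| . $$
Average this over the interval $|t+s(y)|\le r$. The second term becomes
$f(\omega,y)$, where
$$ f(g,y)=\frac1{2r}\int_{|t+s(y)|\le r}\|(1-P(n_tg))\Phi_y\|\,dt . $$
This function is invariant under $\Gamma$ and under the $n_t$. By
\eqref{transport}, \eqref{short} and the Cauchy--Schwarz inequality, it
contributes $O(N^{-\delta/2})$ for each $i$.

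The first terms contribute in total
\begin{equation}\label{first}
\frac1{2r}\int_\Omega\int_{|t|\le2h}W(t)\,\|P_t\Phi_z\|\,dt\,d\omega,
\end{equation}
where $W(t)=\#\{i:|t+s(\tau_iz)|\le r\}$. The integral $\int W^2dt$ is
at most $2r$ times the number of pairs $(i,j)$ satisfying
\eqref{collide}. Lemma \ref{trans} therefore gives
$\int_\Omega\int W^2\,dt\,d\omega\ll rN$. By \eqref{long}, the
expression \eqref{first} is
$\ll r^{-1}(rN)^{1/2}(hN^{-\delta})^{1/2}=N^{1-\delta/2}$.
\endproof

\section{Equidistribution results}

\subsection{Repulsion}

We now show that the moduli without cancellation repel each other.
When they have very different sizes, the smaller ones are used to
contradict the larger. This is similar in spirit to Kozma's argument
for random groups at density one half, cf.~\cite{DJK}.

\begin{thm}\label{main}
Let $\rho$ be purely noncongruence and let $S$ be a finite set of
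primes. There is $A>0$ such that, uniformly over all $S$--numbers $m$,
$$ \sum_{1\le h\le\sqrt m}\|K_\rho(mh)\|^A\ll1 . $$
\end{thm}

\proof
For $0<\epsilon\le1$, let $Q$ be the set of $h\le\sqrt m$ with
$|K(mh)|\ge\epsilon$. Suppose that $|Q|\ge N^6$ for an integer
$N\ge10$. We show that $\epsilon\ll N^{-\delta/4}$.

Assume first that $Q$ contains a sequence $h_1<\dots<h_N$ with
successive ratios at least $N^6$. By Lemma \ref{corr}, for suitable
signs,
$$ N\epsilon\le\int_\Omega\Big\langle\Phi_z,
\sum_i\pm\Phi_{\sigma_{h_i}z}\Big\rangle\,d\omega . $$
The Cauchy--Schwarz inequality, followed by \eqref{transport} for
$\tau=\sigma_{h_i}$, gives
\begin{align*}
(N\epsilon)^2&\ll N+\sum_{i<j}\int_\Omega
|\langle\Phi_{\sigma_{h_i}z},\Phi_{\sigma_{h_j}z}\rangle|\,d\omega\\
&\le N+\sum_{j=2}^N\sum_{i<j}\int_\Omega
|\langle\Phi_z,\Phi_{\sigma_{h_j}\sigma_{-h_i}z}\rangle|\,d\omega .
\end{align*}
For each $j$, Proposition \ref{key} applies with $h=h_j$. Hence
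$\epsilon^2\ll N^{-\delta/2}$.

If there is no such sequence, then $Q$ is covered by fewer than $N$
intervals $[y,N^6y)$, hence by at most $N^3$ intervals $[y,2y]$. One of
these contains at least $N^3$ elements of $Q$. We can choose $N$ of
them as in case (1) of Lemma \ref{trans}, since each choice excludes at
most $N^2$ elements. Taking $h$ to be the largest one chosen, we get
$\epsilon\ll N^{-\delta/2}$ from Lemma \ref{corr} and Proposition
\ref{key}.

Thus $|Q|\ll\epsilon^{-24/\delta}$. Summing over dyadic values of
$\epsilon$, and over the finitely many vectors $e$, proves the theorem
for any $A>24/\delta$.
\endproof

\subsection{Cusps}

\begin{thm}\label{cusps}
Let $G\subset\SL(2,\Z)$ be any finite index subgroup containing $-1$,
and let $S$ be a finite set of primes. There is $A>0$ such that,
uniformly for $Y\ge2$,
$$ \sum_{\substack{Y\le q\le Y^2\\ q\ S\text{--number}}}\cD_G(q)^A\ll1 .
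$$
In particular, for every prime $p$ we have
$\sum_{X\le n\le2X}\cD_G(p^n)^A\ll1$, uniformly for $X\ge1$, with
constants depending on $G$ and $p$.
\end{thm}

\proof
Let $L=\prod_{p\in S}p$, and let $k\ge1$ satisfy
$L^{k-1}\le Y^{1/3}<L^k$. Write $q=mh$, where $m$ is the largest
$k$--th power dividing $q$. Then $h\le Y^{1/3}\le\sqrt m$. Since
$m^{1/k}\le Y^{2/k}\le L^6$, at most $L^6$ values of $m$ occur. The
ratio $q/\varphi(q)$ is bounded on $S$--numbers, so the result follows
from Lemma \ref{reduce} and Theorem \ref{main}.
\endproof

\begin{cor}\label{tower}
Let $p$ be a prime and let $\psi(X)\to\infty$ arbitrarily slowly. There
is a set $\cN_p$ of positive integers, with $O(\psi(X)\log X)$ elements
up to $X$, such that for every $G$,
$$ \cD_G(p^n)\to0\qquad\text{as }n\to\infty,\ n\notin\cN_p . $$
\end{cor}

\proof
Enumerate the countably many sets $\{n:\cD_G(p^n)\ge1/k\}$. By Theorem
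\ref{cusps}, the $i$--th set has at most $c_i\log X$ elements up to
$X\ge2$. Remove from it the elements below $X_i$, where $X_i$ is chosen so
that $\psi(X)\ge c_1+\dots+c_i$ for $X\ge X_i$. Let $\cN_p$ be the
union of the resulting sets.
\endproof

The conjecture of He and Yan also fixes the class of $a$ modulo $p^s$,
in a setting where $\overline G\supset\Gamma_1(M)$. This is included in
the corollary. Apply it to $G\cap G_1$, where $G_1=\pm\Gamma_1(Mp^sp')$ and
$p'\ne p$ is an odd prime. The congruence closure is then $G_1$, and for
$n\ge s$ the $G_1$--cusp of $a/p^n$ determines $a$ modulo $p^s$.

\subsection{Exceptional set}

As in the Landau--Page theorem on exceptional zeros, the argument needs
several exceptional moduli to reach a contradiction. It does not
exclude a lacunary sequence of exceptional exponents, and it gives no
information on large prime denominators. It also leaves open the joint
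distribution of the fractions $\eta a/p^n$, for roots of unity
$\eta\in\Z_p^\times$, which is what \cite{HY} requires for Greenberg's
conjecture at $p\ge5$.

\section{Examples}

We fix a prime $p$ and the set $\cN_p$ of Corollary \ref{tower}. In this
section $a$ is uniform in $(\Z/p^n)^\times$, and limits are taken as
$n\to\infty$ outside $\cN_p$.

\subsection{Homology}

Let $G=\pm\Gamma_1(M)$. Choose a representative for each cusp of $G$,
and let $c(x)$ be the representative equivalent to $x$.

\begin{cor}\label{homology}
For all $M,k\ge1$, the modular symbol $\{c(a/p^n),a/p^n\}_G$ is
asymptotically uniform in $H_1(\overline X_G,\Z/k)$, and asymptotically
independent of $c(a/p^n)$.
\end{cor}

\proof
The map $\gamma\mapsto\{x,\gamma x\}_G$ is a surjective homomorphism
$G\to H_1(\overline X_G,\Z/k)$ which kills the stabilizers of the cusps.
Let $G'$ be its kernel. The cusps of $G'$ above a given cusp of $G$
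have equal widths, dividing $M$, and are labelled bijectively by the
modular symbol. By Wohlfahrt's theorem \cite{Wo}, a congruence subgroup
containing $-1$ whose widths divide $M$ contains $\Gamma(M)$. Since also
$u\in G'$, we have $\overline{G'}=G$. Apply Corollary \ref{tower} to
$G'$.
\endproof

\subsection{Elliptic curves}

Let $E/\Q$ be an elliptic curve of conductor $M$, with newform $f$ and
Hecke eigenvalues $c_r$. Put $\lambda(x)=2\pi i\int_{i\infty}^xf(w)\,dw$,
and let $\Lambda$ be the lattice of periods of $f$ on $X_0(M)$. The next
result is the conjecture of Mazur and Rubin along the tower, jointly for
the plus and minus symbols, outside $\cN_p$.

\begin{cor}\label{elliptic}
Let $\ell$ be an odd prime such that $E[\ell]$ is irreducible. Then
$\lambda(a/p^n)$ lies in $\Lambda\otimes\Z_\ell$, and equidistributes
there for Haar measure. The cases $p=\ell$ and $p\mid M$ are allowed.
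\end{cor}

\proof
There is a prime $r\equiv1$ modulo $M\ell$ with
$\ell\nmid c_r-r-1$. Otherwise, by Chebotarev's theorem, the absolute
Galois group of $\Q(\mu_{M\ell})$ acts unipotently on $E[\ell]$, hence
trivially by irreducibility. The Galois image is then abelian and
preserves the eigenlines of complex conjugation, a contradiction.

The points $rx$ and $(x+j)/r$ are $\Gamma_1(M)$--equivalent to $x$. The
Hecke relation
$$ c_r\lambda(x)=\lambda(rx)+\sum_{j\bmod r}\lambda((x+j)/r) $$
shows that $(c_r-r-1)\lambda(x)$ is a period of $f$ on $X_1(M)$. Thus
all values of $\lambda$ lie in the $\Z_\ell$--span of these periods, and
this span is $\Lambda\otimes\Z_\ell$. Now $\lambda(a/p^n)$ is the sum of
$\lambda(c(a/p^n))$ and the period along the modular symbol of
Corollary \ref{homology}. Apply that corollary with $k$ an arbitrary
power of $\ell$.
\endproof

\subsection{$p$--adic measures}

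Suppose that $E$ has good ordinary reduction at $p$, with unit root
$\alpha$. The $p$--adic $L$--function of $E$ is the Mellin transform of
the measure of \cite{MSD},
$$ \mu(a+p^n\Z_p)=\alpha^{-n}\lambda_\alpha(a/p^n),\qquad
\lambda_\alpha(x)=\lambda(x)-\alpha^{-1}\lambda(px). $$

\begin{cor}
If $p$ is odd and $E[p]$ is irreducible, the values $\mu(a+p^n\Z_p)$
equidistribute in $\Lambda\otimes\Z_p$.
\end{cor}

\proof
Suppose that a nonzero functional $\phi:\Lambda\otimes\Z_p\to\F_p$ kills
all values of $\lambda_\alpha$. Then
$\phi(\lambda(a/p^n))=\alpha^{-n}\phi(\lambda(0))$ does not depend on
$a$, contrary to Corollary \ref{elliptic}. So the values of
$\lambda_\alpha$ span $\Lambda\otimes\Z_p$. The symbol $\lambda_\alpha$
has level $Mp$ and satisfies the same Hecke relation at $r$. The proof
of Corollary \ref{elliptic} now applies on $X_1(Mp)$.
\endproof

\end{document}
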